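\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{The margin of stability of direct images under coverings of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to Y$ be any finite covering of a curve of large genus $g$. We show that every proper subbundle of the direct image of a general vector bundle falls short of the destabilizing degree by more than $\gamma g$, where $\gamma>0$ is an absolute constant. The order of growth is optimal. As a consequence, the line bundles whose direct image is not stable form a set of codimension greater than $\gamma g$. This is a quantitative form of a conjecture of Beauville, for all but finitely many genera.
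\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

We study subbundles of direct images in the following setting.

\begin{assumption}\label{ass}
The map $f:X\to Y$ is a finite morphism of degree $d\ge2$ between smooth, connected, complex projective curves, and $g$ is the genus of $Y$.
\end{assumption}

Our main tool is a Euclidean algorithm for subsheaves and quotients of $f_*L$, driven by elementary modifications of the line bundle $L$.

\subsection{Beauville's conjecture}

Beauville conjectured that $f_*V$ is stable if $g\ge2$ and $V$ is a general vector bundle on $X$, see \cite{Bea00} and \cite[conj.~6.5]{Bea06}. He proved this for \'etale coverings and for $d<(\sqrt3+1)g-1$. Coskun, Larson and Vogt \cite{CLV23} proved it for the general covering in each component of the Hurwitz space. Their survey lists the case of arbitrary coverings as open \cite[rem.~6.7]{CLV26}.

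\subsection{The margin of stability}

We ask, more precisely, how far $f_*V$ is from being unstable.

\begin{defn}
The \emph{margin} of a vector bundle $E$ is the minimum of the numbers $\mu(E)\rk F-\deg F$, taken over all subbundles $0\ne F\subsetneq E$.
\end{defn}

A bundle is stable if and only if its margin is positive. It is $(k,k)$-stable in the sense of \cite{NR78} if and only if its margin exceeds $k$. By Fact~\ref{hir} below, no bundle of rank at least two on $Y$ has margin greater than $g$. Direct images reach this bound up to a constant factor.

\begin{thm}\label{main}
There is an absolute constant $\gamma>0$ with the following property. In the setting of Assumption~\ref{ass}, if $g\ge1/\gamma$ and $V$ is a general vector bundle on $X$ of any given rank and degree, then the margin of $f_*V$ exceeds $\gamma g$.
\end{thm}

There is no condition on the degree, the ramification or the monodromy of $f$.

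\begin{cor}\label{codim}
If $g\ge1/\gamma$, then Beauville's conjecture holds for $f$. Moreover, the set of $L\in\Pic(X)$ for which $f_*L$ is not stable has codimension greater than $\gamma g$.
\end{cor}

Both statements are proved in Section~\ref{sec:end}.

\begin{rem}
The constant $\gamma$ is effective but extremely small. Beauville's conjecture for the finitely many genera $2\le g<1/\gamma$ is \emph{not} settled here.
\end{rem}

\subsection{Idea of proof}

Subsheaves of $f_*L$ of small rank have few moduli, and therefore have small slope when $L$ is general (Section~\ref{sec:small}). Suppose that a subbundle $F$ has nearly maximal slope. The inclusions $f_*L\subset f_*L(x)$ yield maps from $F$ to the corresponding quotients of neighbouring direct images (Section~\ref{sec:links}). Taking kernels and cokernels lowers the ranks while nearly preserving the product of rank and loss of degree (Sections~\ref{sec:pairs} and \ref{sec:alg}). This leads to a subsheaf of small rank and large slope. The procedure is related to the Euclidean reduction of King and Schofield \cite{KS99} and to Dyson's transform in additive number theory.

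\section{Known facts and conventions}

\subsection{Bundles on curves}

We use freely that semistability is preserved by tensor products and finite pull-backs, and that stable bundles of rank $\rho$ on $Y$ depend on $\rho^2(g-1)+1$ moduli.

\begin{fact}[{\cite[thm.~4.4]{Hir86}, \cite[prop.~1.1]{CH10}}]\label{hir}
If $1\le k\le\rho$, every bundle $A$ of rank $\rho$ on $Y$ has a subbundle of rank $k$ and slope at least $\mu(A)-(g-1)(1-k/\rho)-1/k$.
\end{fact}

The next lemma is a generic vanishing statement of the kind studied by Raynaud \cite{Ray82}.

\begin{lem}\label{gv}
Let $V$ be semistable of rank $\rho$ on $X$. If $H^0(V\otimes M)\ne0$ for all $M\in\Pic^n(X)$, then $\mu(V)+n+\rho>g(X)-1$.
\end{lem}
\begin{proof}
Let $V_M\subset V$ be the subbundle generically generated by $H^0(V\otimes M)$. Then $V_M\subset V_{M(x)}$, so the generic ranks agree in two consecutive degrees $j,j+1$ with $n\le j<n+\rho$. Hence $V_M=V_{M(x-x')}$ for general $M\in\Pic^j(X)$ and general $x,x'$. Thus $V'=V_M$ does not depend on the general $M$.

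For general $M$ of degree at least $j$, the bundle $V'\otimes M$ is generically generated. The generic value of $h^1(V'\otimes M)$ is therefore the same in all these degrees, and so is zero. It follows that $\mu(V)+j\ge\mu(V')+j>g(X)-1$.
\end{proof}

\subsection{Pencils of matrices}

\begin{lem}\label{kron}
Consider a pencil of $b\times a$ matrices over an algebraically closed field, with $a\le b\le2a$. Suppose that kernel and cokernel of the general member have dimension at most $\theta$, and that the rank nowhere drops by more than $1+\theta$. Then the endomorphism algebra of the pencil has dimension at most $a+15\theta a$.
\end{lem}
\begin{proof}
Kronecker's normal form \cite[ch.~XII]{Gan59} has at most $2\theta$ singular blocks, and at most $1+\theta$ Jordan blocks for each eigenvalue. Maps between Jordan blocks contribute at most $(1+\theta)a$. Maps between singular and Jordan blocks contribute at most $2\theta a$. Maps between singular blocks contribute at most $4\theta(a+b)$.
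\end{proof}

\subsection{Families}

Fix an integer $e$. Write $E_L=f_*L$, and let $\mu$ be the slope of $E_L$ for $L\in\Pic^e(X)$, so that $\chi(L)=d(\mu-g+1)$.

\begin{defn}
A \emph{left family} is a flat family of non-zero subsheaves $A\subset E_L$, parametrized by an irreducible variety that is smooth over $\Pic^e(X)$, and equivariant for the action $(L,A)\mapsto(L\otimes f^*P,A\otimes P)$ of $\Pic^0(Y)$. A \emph{right family} is such a family of generically surjective maps $E_L\to C$ to non-zero bundles. Their \emph{losses} are
\[
\ell(A)=\mu\rk A-\deg A,\qquad \ell(C)=\deg C-\mu\rk C .
\]
\end{defn}

We denote a family and its members by the same letter. Since $E_L^*=f_*(K_{X/Y}\otimes L^{-1})$, duality exchanges left and right. A \emph{descendant} of a family is a family, smooth over the given one, of subsheaves of the $A$, respectively of generically surjective maps out of the $C$.

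Each construction below is applied to general members and commutes with twisting by $\Pic^0(Y)$. It yields a family once we choose a dominant component of the parameter space and shrink it, which we do tacitly. For instance, to \emph{stabilize} a family is to pass to a stable subbundle of maximal slope, respectively to a stable quotient of minimal slope.

A general line bundle with $\chi\le0$ has no sections. By Riemann--Roch, $\mu_{\max}(E_L)\le\lceil\mu\rceil$ for general $L$. Every family thus satisfies
\begin{equation}\label{crude}
\ell\ge-\rk .
\end{equation}

\section{Families of small rank}\label{sec:small}

\begin{prop}\label{var}
Let $A$ be a left family of stable bundles of rank $\rho$, whose image in the moduli space has dimension $v$. Then $v+\rho>d\,(g-1-\ell(A)/\rho)$.
\end{prop}
\begin{proof}
Some fixed member $A$ maps non-trivially to $E_L$ for all $L$ in a subvariety of codimension at most $v$. Adding the curve $X$ to a proper subvariety of the Jacobian raises its dimension. Hence $H^0(f^*A^*\otimes M)\ne0$ for all $M\in\Pic^{e+v}(X)$, and Lemma~\ref{gv} applies.
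\end{proof}

From now on, $\gamma$ is smaller than a bound depending only on the other constants that we introduce, all of which are absolute. We assume $\gamma g\ge1$.

Coverings with $d\le g/2$ are handled by Beauville's argument with line subbundles. By duality it suffices to consider a left family of rank $r\le d/2$ and loss $\ell$. Fact~\ref{hir} with $k=1$ and Proposition~\ref{var} give $g+1>d\bigl((g-1-\ell)/r-1\bigr)$. Thus $\ell>(g-3-d)/2>\gamma g$. We therefore assume $d>g/2$, and set
\[
R=\sqrt{\gamma gd},\qquad R'=(R^2d)^{1/3}.
\]
Then $R\ge\sqrt d$. The ratios $d/R$ and $R'/R$ tend to infinity as $\gamma\to0$, uniformly in $g$ and $d$.

\begin{prop}\label{small}
A family of rank $\rho\le R'$ has loss $\ell\ge\frac g{20}\min(\rho,d/\rho)$.
\end{prop}
\begin{proof}
If $\rho\le\sqrt d/2$, stabilize and apply Proposition~\ref{var} with $v\le d(g-1)/4+1$.

Otherwise let $k=\lceil d/(8\rho)\rceil$, so that $k\le d/(4\rho)<\rho$. Take a subbundle of rank $k$ as in Fact~\ref{hir} and stabilize it. Proposition~\ref{var} gives
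\[
k^2(g-1)+1+k>d\Bigl(\frac{(g-1)k}\rho-\frac1k-\frac\ell\rho\Bigr).
\]
Hence $d\ell/\rho>3(g-1)d^2/(32\rho^2)-10\rho$. Since $\rho\le\gamma gd^2/\rho^2$, the claim follows.
\end{proof}

In particular, there is a number $H$, tending to infinity as $\gamma\to0$, such that for every family
\begin{equation}\label{HR}
\ell\le\rk\quad\Longrightarrow\quad\rk\ge HR .
\end{equation}

\section{Links between left and right families}\label{sec:links}

\subsection{Setup and notation}

Let $A$ be a left family, $C$ a right family, and $Z$ an effective divisor of degree $m$ on $X$. Choose members $A\subset E_{L'}$ and $E_L\to C$, and an effective divisor $D$ with $L'(D)\cong L(Z)$. The resulting rational map
\[
A\subset E_{L'}\subset E_{L(Z)}\dashrightarrow C
\]
is called a \emph{$Z$-link}. Let $c(Z)$ be the maximal rank of a $Z$-link, and let $t(Z)=\max_{x\in X}c(Z+x)$. By smoothness, every link is a limit of links with general members and general $D$. The numbers $c$ and $t$ are therefore unchanged by shrinking. They do not increase on passing to descendants.

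We say that $(A,C)$ \emph{absorbs} $Z$ if $Z=Z'+Z''$ with $Z',Z''\ge0$, all members $A$ lie in $E_{L(-Z')}$, and all maps $E_L\to C$ extend to $E_{L(Z'')}$. All $Z$-links are then morphisms. One more point $x$ can be absorbed on either side, at the cost of changing one degree by at most one: replace $A$ by $A\cap E_{L(-Z'-x)}$, or replace $C$ by the sheaf $C^x$ generated by $C$ and $E_{L(Z''+x)}$. Since $X$ is irreducible, both modifications are non-trivial for general $x$.

Suppose that $Z$ is absorbed. For $M$ of degree $e-\deg Z'+i$, let $S_i(M)\subset E_M$ be the sum of all members $A\subset E_{L(-Z')}$, over all inclusions $L(-Z')\subset M$. For $0\le i\le m$, let $\pi_M:E_M\to\prod C$ be the map to the product of all members $C$, over all inclusions $M\subset L(Z'')$. For a fixed point $x$, extend $\pi_M$ rationally and put
\[
G_i(M)=\pi_M\bigl(S_{i+1}(M(x))\bigr).
\]
This is a vector bundle. Ranks and degrees refer to general $M$. An inclusion $M\subset M'$ induces a map $G_i(M)\to G_j(M')$.

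\subsection{Vanishing of links}

\begin{prop}\label{tower}
Suppose that $(A,C)$ absorbs $Z$ and that $c(Z)=0$.
\begin{enumerate}
\item For general $x$ we have $c(Z+x)>0$. Moreover, $t(Z)\le d/(m+1)$.
\item If $\epsilon\ge0$ and $\mu(C)-\mu(A)\le\epsilon$, then $m^2\le4(\epsilon+3)d$.
\item If in addition the members of both families are stable and $x$ is general, then $\rk G_i\ge m/(2\epsilon+6)$ for some $i$.
\end{enumerate}
\end{prop}
\begin{proof}
For general $x$, the general $(Z+x)$-link maps onto $C^x/C\ne0$. For any $x$, the general $(Z+x)$-link factors through each $G_i$. Since $c(Z)=0$, the bundle $G_i(M)$ is a quotient of $S_{i+1}(M(x))/S_i(M)$. Therefore
\begin{equation}\label{sum}
\textstyle\sum_{i=0}^m\rk G_i\le d,
\end{equation}
and (1) follows.

For the remaining assertions we may stabilize and take $x$ general. All $G_i$ are then non-zero. Put $w=\deg-(\lfloor\mu(A)\rfloor-1)\rk$. On a non-zero sheaf generated by members of $A$, this additive function is at least $\max(1,\rk)$. A subsheaf of colength at most one in $G_i$ embeds into a sum of members of $C$. Hence $w(G_i)\le(\epsilon+3)\rk G_i$.

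Let $p\le i<j$ and $w(G_j)<p$. We claim that $G_i(M(-D))\to G_j(M)$ is surjective for general $M$ and general $D$ of degree $j-i$. Write $J(D)$ for the image. Along a general increasing chain of divisors of degrees $j-p,\dots,j$, these images decrease, and each strict step lowers $w$. Two consecutive images therefore agree. So there is a degree $\delta>j-p$ such that $J(D)=J(D-x')$ for general $D$ of degree $\delta$ and every $x'\in D$. Changing one point at a time, we see that $J(D)$ is independent of the general $D$ of degree $\delta$. These images generate $G_j(M)$, so each equals $G_j(M)$. The claim follows.

This surjection is not an isomorphism. Otherwise the rational map $M\mapsto\det G_j(M)$ would be invariant under translation by $X-X$, hence constant. That contradicts $G_j(M\otimes f^*P)=G_j(M)\otimes P$.

Thus the bundles $G_i$ with $i\ge p$ and $w(G_i)<p$ have distinct ranks, all less than $p$. In total, at most $2p-1$ indices satisfy $w(G_i)<p$. The $h$-th smallest of the numbers $w(G_i)$ is then at least $(h-1)/2$. This gives (3), and together with \eqref{sum} it gives (2).
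\end{proof}

\subsection{Differences of ranks}

\begin{prop}\label{gap}
Fix a constant $\Lambda$. If $\delta=|\rk A-\rk C|$ lies in $[\sqrt d,10R]$, then $\ell(A)+\ell(C)>\Lambda R^2/\delta$.
\end{prop}
\begin{proof}
We may assume $\Lambda\ge1000$. Suppose that the total loss is at most $z=\Lambda R^2/\delta$. Absorb a divisor $Z$ of degree $\lceil z\rceil$. The total loss is now at most $3z$.

As long as both ranks exceed $\delta$, inequality \eqref{crude} gives $\mu(C)-\mu(A)\le\epsilon:=6z/\delta+4$. Since $4(\epsilon+3)d<z^2$, there is a non-zero $Z$-link. Replace $A$ by its kernel, and $C$ by its cokernel modulo torsion. This preserves $\delta$ and does not increase the total loss.

In the end the smaller rank is at most $\delta$, and the corresponding loss is non-negative by Proposition~\ref{small}. The other family has rank in $[\delta,2\delta]$ and loss at most $3z$. Proposition~\ref{small} then gives $3\Lambda\ge1/(40\gamma)$, which is false.
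\end{proof}

\section{Pairs}\label{sec:pairs}

Until Section~\ref{sec:concl} we assume, for a contradiction, that the general $E_L$ has margin at most $\gamma g$. There is then a left family of proper subbundles $F$ with $\ell(F)\le\gamma g$.

\subsection{Pairs and cuts}

\begin{defn}
A \emph{pair} consists of descendants $A$ of $F$ and $C$ of $E_L/F$, with stable members, and of numbers $\alpha\le\mu\le\beta$ such that $\mu(A)\ge\alpha$, $\mu(C)\le\beta$ and $\epsilon:=\beta-\alpha\le1$. We write $a\le b$ for the two ranks, and set
\[
s=a+b,\qquad\lambda=\epsilon b,\qquad\Delta=\epsilon ab .
\]
\end{defn}

Every pair satisfies $s\le d$, $\ell(A)+\ell(C)\le\lambda$ and, by \eqref{HR}, $a\ge HR$. By Proposition~\ref{small}, both $r=\rk F$ and $d-r$ exceed $R'$. Taking $\alpha=\mu-\gamma g/r$ and $\beta=\mu+\gamma g/(d-r)$ and stabilizing, we obtain a pair with $\Delta\le R^2$.

A rational map $A\dashrightarrow C$ \emph{has $n$ poles} if it becomes a morphism after $C$ is enlarged by colength at most $n$, or equivalently after $A$ is shrunk by colength at most $n$. We use three operations.

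\emph{Cutting one side.} Enlarge $C$ and divide by the saturated images of one or several maps with $n$ poles in total. The result $C'$ satisfies $\deg C'-\alpha\rk C'\le\epsilon\rk C+n$. After raising $\beta$ accordingly, we have
\begin{equation}\label{cut}
\Delta'=\Delta+n\rk A .
\end{equation}
Dually, cutting $A$ down to a common kernel gives $\Delta'=\Delta+n\rk C$.

\emph{Cutting both sides.} Pass to the kernel and the torsion-free cokernel of a single map with $n$ poles, whose image $I$ has rank $c<a$. The numbers $\deg I-\alpha c$ and $\beta c+n-\deg I$ are non-negative and have sum $\epsilon c+n$. Lower $\alpha$ by the first divided by the rank of the kernel, and raise $\beta$ by the second divided by the rank of the cokernel. Then
\begin{equation}\label{dcut}
\Delta'\le(b-c)(\epsilon a+n)\le(1-c/b)\Delta+nb .
\end{equation}

\emph{Stabilizing.} This keeps $\alpha$ and $\beta$, and scales $\Delta$ with the ranks.

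Every cut is followed by stabilization. The result is a pair as long as $\epsilon\le1$.

\subsection{Long divisors without links}

Put $\eta=10^{-6}$.

\begin{lem}\label{reset}
Suppose that a pair absorbs a divisor $Z$ of degree $m\ge1$, with $c(Z)=0$ and $m\ge\eta\lambda$. Then there is a pair with $s'\le s$ and $\Delta'\le20d/\eta$.
\end{lem}
\begin{proof}
Repeat the following as long as $am\ge10d$, where $c=c(Z)$. If $c=0$, add a point to $Z$, absorb it on the larger side and stabilize. If $0<c\le b-a$, cut the larger side by a link of rank $c$. If $c>b-a$, cut both sides. By Proposition~\ref{tower}, we always have $c\le d/m$ and $m\le4\sqrt d+1$, so the process ends.

We claim that $\Omega=(\lambda/m)\exp(-d/(am))$ stays at most $1/\eta$. Stabilizing and cutting the larger side do not increase $\Omega$. When both sides are cut, \eqref{dcut} gives
\[
\frac{\lambda'}\lambda\le1+\frac{c(b-a)}{b(a-c)}\le\exp\Bigl(\frac dm\Bigl(\frac1{a-c}-\frac1a\Bigr)\Bigr),
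\]
so $\Omega$ does not increase either. Adding a point raises $\lambda$ and $m$ by one. If $\lambda<4m$, the new value of $\Omega$ is at most $4$. Otherwise $\Omega$ is multiplied by at most $\exp\bigl(1/\lambda-0.9/(m+1)\bigr)\le1$.

Before each stabilization $am\ge9d$. Hence $\lambda\le2m/\eta\le10R/\eta$ throughout. The ranks before stabilization are at least $0.9HR$, so $\epsilon\le1$ is preserved. At the end, $\Delta=\lambda a\le20d/\eta$.
\end{proof}

\subsection{Pairs of nearly equal ranks}

\begin{prop}\label{pencil}
Fix a constant $\Lambda$. Consider a pair with $\Delta\le\Lambda R^2$ and $b-a<R$, and let $n=\lceil200\Delta/d\rceil+201$. Then there are maps $A\dashrightarrow C$ with $n$ poles, involving general members of both families, whose kernel and image both have rank at least $R$.
\end{prop}
\begin{proof}
By duality let $\rk A=a$. Note that $nd=O(R^2)$ and $\lambda+n\le R$. Proposition~\ref{gap} gives $b-a<\sqrt d$.

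\emph{Step 1: a linear space of maps.} Since $F\to E_L/F$ vanishes, there is an irreducible family of vanishing $0$-links $A\subset E_L\to C$ that dominates both families. Take a general one and a general point $x$. Deform $A$ to $A_\tau\subset E_{L(x-x_\tau)}$, where $x_\tau$ has coordinate $\tau$ and $x_0=x$. The maps $A_\tau\subset E_{L(x)}\to C^x$ vanish for $\tau=0$. Their compositions with $C^x\to C^x/C$ vanish to order exactly one. The derivative at $\tau=0$ is therefore a map $u_x:A\to C^x$ with a pole at $f(x)$. Its restriction to a subsheaf $A'$ still has a pole, unless $A'\subset E_{L(-x)}$.

For general $x_1,\dots,x_n$, the maps $u_{x_i}$ span an $n$-dimensional space $U$ of maps $A\to C^+$, where $C^+/C$ has length $n$. Assume that $U$ contains no map with the required property.

\emph{Step 2: there are no members of small rank.} Suppose that the general such space contains a map of rank $c$, with $0<c<R$. If $c\ge\sqrt d$, its kernel and $C$ contradict Proposition~\ref{gap}. If $c<\sqrt d$, intersect the kernels of such maps for successive general choices of the $x_i$. By Step~1 the rank drops each time. After at most $2\sqrt d$ steps, the difference of ranks lies in $[\sqrt d,3\sqrt d]$ and the total loss is at most $R+2n\sqrt d$. This also contradicts Proposition~\ref{gap}.

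Kernel and cokernel of every non-zero $u\in U$ thus have rank less than $2R$. Their losses are at most $\lambda+n$. By Proposition~\ref{small}, their ranks are at most $20(\lambda+n)/g$, which is at most $\theta:=d/(100a)$.

\emph{Step 3: degeneracy divisors.} Let $p$ be the generic rank on $Y\times\mathbb P(U)$. Suppose that the rank drops by $k$ along a prime divisor $\mathcal D$ dominating $Y$. For general $u$, the section $\wedge^pu$ has at most $\lambda+n$ zeros. So $\mathcal D$ has degree at most $(\lambda+n)/k$ on $Y\times\{u\}$.

If this degree is at least $n-1$, then $k\le(\lambda+n)/(n-1)\le1+\theta$. Otherwise, choose $u$ in the intersection of $n-1$ fibres of $\mathcal D\to Y$, which are hypersurfaces in $\mathbb P^{n-1}$. Then $Y\times\{u\}\subset\mathcal D$, and Step~2 gives $k\le\theta$. Lemma~\ref{kron} therefore applies to a general pencil $u_0,u_1\in U$, over the geometric generic point of $Y$.

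\emph{Step 4: counting moduli.} First order deformations of $(A,C^+,u_0,u_1)$ are classified by $\mathbb H^1$ of the complex
\[
\mathcal End(A)\oplus\mathcal End(C^+)\longrightarrow\mathcal Hom(A,C^+)^{\oplus2}.
\]
Its kernel $\mathcal K$ and cokernel $\mathcal Q$ satisfy $\rk\mathcal Q\le\rk\mathcal K\le a+15\theta a\le0.65\,d$. Subsheaves of the two terms have degree at most $nb$ and $2(\Delta+na)$, respectively. Hence $-\deg\mathcal K$ and the degrees of all subsheaves of $\mathcal K$ and $\mathcal Q$ are at most $O(R^2)$. A globally generated sheaf has $h^0\le\deg+\rk$, so
\[
\dim\mathbb H^1=h^1(\mathcal K)+h^0(\mathcal Q)\le0.65\,(g+1)d+O(\gamma gd).
\]
The Kodaira--Spencer map of the family $A$ factors through $\mathbb H^1$ on the parameter space of these quadruples. This bounds the number $v$ in Proposition~\ref{var}, which however exceeds $(g-3)d$, a contradiction.
\end{proof}

\section{The Euclidean algorithm}\label{sec:alg}

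Choose large absolute constants $C_0$ and $q_0$, in this order. Let $P_0$ be a pair with $s$ minimal among those with $\Delta\le C_0R^2$. Every pair with smaller $s$ satisfies
\begin{equation}\label{min}
\Delta>C_0R^2,\qquad\lambda>C_0,\qquad\deg Z<\eta\lambda\ \text{ if $Z$ is absorbed and }c(Z)=0 .
\end{equation}
The last assertion follows from Lemma~\ref{reset}.

\subsection{The moves}

We construct pairs $P_0,P_1,\dots$. Each absorbs a current divisor $Z$, initially zero. We may also hold a \emph{mark} $(Z^*,q)$, where $Z^*\le Z$ and $c(Z^*)=0$. Initially there is none. We write $t^*=t(Z^*)\ge1$, computed for the current pair, and $Q=(d/s)^{1/10}$.

\emph{Thin move.} This is used if there is a mark and $a<q^3t^*$. Take a $(Z^*+x)$-link of rank $t^*$, which has one pole. Cut the larger side if $b>2a$, and both sides otherwise. The divisor $Z$ is unchanged.

\emph{Ordinary move.} This is used in all other cases and has three steps.
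\begin{enumerate}
\item If $c(Z)>0$, let $Z_1=Z$. If $c(Z)=0$, let $Z_1=Z+x$, where $c(Z+x)=t(Z)$. In the latter case, make $(Z,Q)$ the new mark if $Q\ge q_0$, $\deg Z\ge Q$ and $t(Z)\le a/Q^3$. Put $c=c(Z_1)$.
\item If $c>b/2$, make a \emph{preliminary cut} of the smaller side, as follows. If there is a mark, use $\lceil q^2\rceil$ successive links, each of the current rank $t^*$. If there is no mark and $b-a<R$, use the map from Proposition~\ref{pencil}. Otherwise do nothing.
\item Absorb $Z_1$ on the larger side, cut that side by a $Z_1$-link of maximal rank, and replace $Z$ by $Z_1$.
\end{enumerate}
A thin move lowers $s$ by at least $t^*$, and an ordinary move lowers it by at least $c$.

Let $K_i$ be the maximum of $C_0$ and the numbers $\Delta_h/R^2$ for $h\le i$. We continue as long as $a_i\ge K_i^{20}R$.

\subsection{Estimates}

\begin{prop}\label{run}
There is an absolute constant $C_1$, independent of $C_0$, such that the following holds.
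\begin{enumerate}
\item The move starting at $P_i$ yields a pair, and $\Delta\le300K_iR^2$ during the move.
\item For $1\le i\le j$, we have $\Delta_j\le C_1\min(a_i/a_j,\,s_i/s_j)^{10\eta}\Delta_i$.
\item We have $300K_j\le q^{1/1000}$, where $q$ comes from the mark held at $P_j$, and $q=q_0$ if there is none.
\item If there is a mark, then $t^*\le a/q$.
\item We have $a_{i+1}\ge\min(a_i,R')/K_i^5$.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on the number of moves. Assertion (3) makes Proposition~\ref{pencil} applicable when there is no mark.

(1) The bound on $\Delta$ follows from \eqref{cut} and \eqref{dcut}. To see that $\epsilon\le1$, it suffices to check that after each cut both ranks are at least $R$ and one is at least $a_i/2$. This is clear for thin moves, by (4), and for ordinary moves with $c\le b/2$.

Let $c>b/2$. A preliminary cut leaves rank at least $R$; if there is a mark, it removes at most $2q^2t^*\le a/2$. Let $a'$ be the smaller rank after the second step. It remains to see that $b-a'\ge R$. Without a mark this holds by construction. With a mark, $t^*$ never increases, so
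\begin{equation}\label{room}
b-a'\ge q^2t^*
\end{equation}
for the current value of $t^*$. If $b-a'<R$, then $t^*\le R$. At most $R+1$ further cuts of the same kind would bring the difference of ranks into $[R,2R]$, with total loss at most $3R$. This contradicts Proposition~\ref{gap}.

(2) Call the terms involving $n$ in \eqref{cut} and \eqref{dcut} \emph{costs}. There are three kinds.

Thin moves and marked preliminary cuts cost at most $2Q^3$ times the decrease of $s$ in the move. Their total is at most $2\int_0^d(d/\sigma)^{3/10}\,\mathrm d\sigma\le3d$.

A move that uses Proposition~\ref{pencil} lowers $s$ by at least a quarter. From $P_1$ on, its preliminary cut multiplies $\Delta$ by at most $1+201s/d$. The product of these factors is bounded absolutely.

Finally, adding a point to $Z$ costs $a$. To account for this, put $m=\deg Z$ and $\Phi=\Delta-ma$. Either $Z=0$, or $c(Z-x)=0$ for the point $x$ added last. So \eqref{min} gives $m+1\le3\eta\lambda$, and $\Phi\ge(1-3\eta)\Delta$. Stabilizing does not increase $\Phi$. A cut that changes the smaller rank from $a$ to $a''$, and $s$ to $s''$, raises $\Phi$ by its costs of the first two kinds, and in addition by at most
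\[
(m+1)(a-a'')\le3\eta\Delta\,(1-a''/a).
\]
If $a''<a$, then $b\le2a$, and so $1-a''/a\le\min\bigl(\log(a/a''),\,3\log(s/s'')\bigr)$. Multiplying the resulting factors proves (2).

(3) Consider first the moves that start with $Q\le q$, that is, with $s\ge d/q^{10}$. By (1) and (2), they leave $K\le300^2C_1C_0\,q^{100\eta}$. The later moves up to $P_j$ set no mark. When one of them adds a point to $Z$, either $m<Q$, and the cost is at most $d/\max(1,m)^{10}$, or else the cost is at most $Q^3c$. These costs add up to at most $5d$. The later moves thus increase $K$ by a bounded factor. Since $100\eta=10^{-4}$ and $q\ge q_0$, the claim follows.

(4) By \eqref{min}, (1) and (3), stabilizing divides a rank by at most $q^{1/1000}$. An ordinary move with a mark starts with $a\ge q^3t^*$. Using \eqref{room}, we see that it ends with $a\ge q^{3/2}t^*$.

For a thin move, \eqref{cut} and \eqref{dcut} give $\Delta'\le(a'/a)^{1/4}\Delta+\text{cost}$, because $1-z/2\le(1-z)^{1/4}$ for $0\le z\le1/2$. Suppose that a sequence of thin moves leads to $a<qt^*$. Then $a$ has dropped by a factor of at least $q^{1/2}$. Hence $\Delta\le q^{-1/8+1/1000}R^2+3d\le4R^2$, contrary to \eqref{min}.

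(5) If a pair has $a\le R'$, Proposition~\ref{small} gives $\epsilon a^2\ge R^2$, and so $a\ge bR^2/\Delta$. After one cut and stabilization, the larger rank is at least $1/(600K_i)$ times the previous smaller rank. A move contains at most two such steps, and $K_i\ge C_0$ is large.
\end{proof}

\section{The margin of stability, Proof of Theorem~\ref{main}}\label{sec:end}

The algorithm brings the ranks close to $R$, but $K_i$ need not stay bounded. We compensate for this by using the mark to adjust ranks in small steps.

\subsection{Choice of two pairs}

Let $j$ be the first index with $a_j\le K_j^{100}R$, and put $K=K_j$. Since $a_j\ge HR$, Proposition~\ref{run}(3) shows that a mark $(Z^*,q)$ is held at $P_j$. We have
\[
K^{1000}\le q\le(d/s_j)^{1/10},\qquad q\le\deg Z^*\le4\sqrt d .
\]
In particular $R'\ge K^{100}R$. Assertions (1) and (5) of Proposition~\ref{run} give $a_j\ge K^{90}R$. By (2), all later $K_i$ are at most $K^2$. By (5), the algorithm thus reaches a pair $P_l$ with
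\[
K^{60}R\le a_l\le K^{70}R,\qquad\Delta_l\le K^2R^2 .
\]
By duality we assume that $C$ is the smaller side of $P_j$. Set $n=\lceil K^{80}\rceil$.

\subsection{Right families of many ranks}

\begin{lem}\label{fine}
There is an interval of length $nR$ in $[0,na_j]$ such that each of its closed subintervals of length $2R$ contains the rank of a right family with loss at most $7R$.
\end{lem}
\begin{proof}
We work with $P_j$ and $Z^*=Z'+Z''$. Put $m=\deg Z^*$ and $p=\lceil R\rceil$. Then
\[
m\ge8n,\qquad nt^*\le R,\qquad np\le a/2,\qquad\epsilon na\le R .
\]
For $0\le i\le m$, consider tuples consisting of a line bundle $M$ of degree $e-\deg Z'+i$, members $C_1,\dots,C_n$, and inclusions $M\subset L_\nu(Z'')$ for $1\le\nu\le n$. These tuples form finitely many irreducible families $\mathcal T$. Let $\rho_{\mathcal T}(h)$ be the rank of the span of $S_{i+1}(M(x_1)),\dots,S_{i+1}(M(x_h))$ in the generic fibre of $\bigoplus C_\nu$, for a general tuple and general points. By submodularity of the rank, $\rho_{\mathcal T}$ is concave.

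We claim that $\rho_{\mathcal T}(p)\ge np$ for some $\mathcal T$. If not, then $\rho_{\mathcal T}(p+1)-\rho_{\mathcal T}(p)<n$ for all $\mathcal T$. Fix general points $x_1,\dots,x_p$. The case $i=m$ shows that the images of all $(Z^*+x_h)$-links, $h\le p$, span a subspace of rank less than $np$ in a general member $C$. Cut $C$ by these images and stabilize. We obtain a descendant $C'$ with $\mu(C')\le\alpha+2(\epsilon a+p)/a\le\alpha+1$.

Apply Proposition~\ref{tower}(3) to $(A,C')$, the divisor $Z^*$ and a general point $x_{p+1}$. For some $i$ we have $\rk G_i\ge n$. Hence there are $n$ members of $C'$ in whose sum the image of $S_{i+1}(M(x_{p+1}))$ has rank at least $n$. By semicontinuity, we may take this tuple general in its component. All $S_{i+1}(M(x_h))$ with $h\le p$ map to zero in these members. Thus $\rho_{\mathcal T}(p+1)-\rho_{\mathcal T}(p)\ge n$ for some $\mathcal T$, a contradiction. The claim is shown.

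For such a $\mathcal T$, let $\widetilde C$ be the image of $E_{M(x_1+\dots+x_p)}$ in the generic fibre of $\bigoplus C_\nu$. It has rank at most $na$, and $\deg\widetilde C-\alpha\rk\widetilde C\le\epsilon na+p$. Divide it successively by the saturated images of the members of $A$ that occur in the $S_{i+1}(M(x_h))$. The inequality persists. Each step lowers the rank by at most $nt^*\le R$, and all steps together lower it by at least $np$.

Finally, $|\deg M-e|\le m\le4R$. Modifying along a fixed divisor turns the non-zero quotients into right families over $\Pic^e(X)$, with loss at most $R+p+4R\le7R$.
\end{proof}

\subsection{Left families of approximately prescribed rank}

\begin{lem}\label{adjust}
Consider a pair with $b\le d/10$. Let $U$ be zero or a left family, of rank $u\le d/10$ and loss at most $\ell$, where $\ell\ge0$. Let $u'\le d/10$, and suppose that
\[
\ell':=\ell+\epsilon\,(|u-u'|+3b)+12R\le u'.
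\]
Then there is a left family, or the zero sheaf, with loss at most $\ell'$ and rank within $a$ of $u'$.
\end{lem}
\begin{proof}
To lower the rank, absorb a divisor of degree $\lceil5\sqrt d\rceil\le6R$ on $U$, and pass repeatedly to kernels of links $U\to C$. By Proposition~\ref{tower}(2), non-zero links exist as long as the loss of $U$ is at most its rank. Each step lowers the rank by at most $\rk C$, and raises the loss by at most $\epsilon$ times the change of rank. To raise the rank, apply the dual procedure to $E_L/U$ modulo torsion, using links from $A$, and take the kernel of the resulting map on $E_L$.

First use the larger side of the pair until the rank has reached or passed $u'$ in the corresponding direction. Then use the smaller side until it reaches or passes $u'$ in the other direction. The changes of rank add up to at most $|u-u'|+3b$.
\end{proof}

\subsection{End of proof}\label{sec:concl}

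Let $u'$ be the midpoint of the interval in Lemma~\ref{fine}, so that $nR/2\le u'\le na_j$. Apply Lemma~\ref{adjust} to $P_j$ and $U=0$. We obtain a left family with loss at most $14R$ and rank within $K^{100}R$ of $u'$. Apply the lemma once more with $P_l$, for which $\epsilon\le K^{-118}$. The result is a left family with loss at most $28R$ and rank within $K^{70}R$ of $u'$.

By Lemma~\ref{fine}, there is a right family with loss at most $7R$ whose rank differs from this one by a number in $[R,3R]$. This contradicts Proposition~\ref{gap}. The assumption of Section~\ref{sec:pairs} is therefore false, and Theorem~\ref{main} holds for line bundles.

For bundles of rank $k$ we use Beauville's reduction. Choose a connected \'etale covering $\pi:X'\to X$ of degree $k$, and a general line bundle $L'$ on $X'$ of the given degree. The bundle $V=\pi_*L'$ has the given rank and degree, and $f_*V=(f\circ\pi)_*L'$ has margin greater than $\gamma g$. This is an open condition on $V$, and the stack of such bundles is irreducible. Theorem~\ref{main} follows. \qed

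\begin{proof}[Proof of Corollary~\ref{codim}]
The first assertion is immediate. Suppose that $f_*L$ fails to be stable on a subvariety of codimension $v$. As in Proposition~\ref{var}, a general line bundle has the form $L(D)$, with $L$ in this subvariety and $D$ effective of degree $v$. A destabilizing subbundle of $f_*L\subset f_*L(D)$ shows that the margin of $f_*L(D)$ is at most $v$. Hence $v>\gamma g$.
\end{proof}

\begin{thebibliography}{CLV26}

\bibitem[Bea00]{Bea00} A.~Beauville, \emph{On the stability of the direct image of a generic vector bundle}, preprint, 2000.

\bibitem[Bea06]{Bea06} A.~Beauville, \emph{Vector bundles on curves and theta functions}, Adv. Stud. Pure Math. \textbf{45} (2006), 145--156.

\bibitem[CH10]{CH10} I.~Choe and G.~H.~Hitching, \emph{Secant varieties and Hirschowitz bound on vector bundles over a curve}, arXiv:0905.1600.

\bibitem[CLV23]{CLV23} I.~Coskun, E.~Larson and I.~Vogt, \emph{Generic Beauville's conjecture}, arXiv:2307.04730.

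\bibitem[CLV26]{CLV26} I.~Coskun, E.~Larson and I.~Vogt, \emph{Stability of natural bundles on curves}, arXiv:2602.03944.

\bibitem[Gan59]{Gan59} F.~R.~Gantmacher, \emph{The theory of matrices}, vol.~2, Chelsea, New York, 1959.

\bibitem[Hir86]{Hir86} A.~Hirschowitz, \emph{Probl\`emes de Brill--Noether en rang sup\'erieur}, preprint, Nice, 1986.

\bibitem[KS99]{KS99} A.~King and A.~Schofield, \emph{Rationality of moduli of vector bundles on curves}, Indag. Math. \textbf{10} (1999), 519--535.

\bibitem[NR78]{NR78} M.~S.~Narasimhan and S.~Ramanan, \emph{Geometry of Hecke cycles I}, in: C.~P.~Ramanujam, a tribute, Springer, 1978, 291--345.

\bibitem[Ray82]{Ray82} M.~Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982), 103--125.

\end{thebibliography}

\end{document}
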